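\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\m thbb{Z}}
\renewcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Time-periodic solutions for self-gravitating collisionless matter]{Time-periodic solutions of\\ the spherically symmetric\\ Vlasov--Poisson and Einstein--Vlasov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

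\begin{document}

\begin{abstract}
We consider a spherically symmetric collisionless gas moving in its own gravitational field, Newtonian or relativistic. We prove that there are non-stationary time-periodic solutions with a compactly supported Lipschitz distribution function and a smooth field. In the Newtonian case they accumulate at every compactly supported spherical steady state. In general relativity they give asymptotically flat spacetimes, with a black hole or with a regular centre, which are periodic but not stationary. We require the ratio of orbital frequency and field frequency to be Diophantine on the level curves of the distribution function. The small divisors then cost $9/8$ derivatives, while velocity averaging and the field equations return $5/4$, so that degree theory applies.
\end{abstract}

\maketitle
\tableofcontents

\section{A simple galaxy model}

We begin with the Newtonian model. A spherical galaxy is described by a distribution function $f(t,x,p,L)\geq 0$, where $x$ is the distance from the centre, $p$ the radial momentum and $L$ the squared angular momentum. Suppose that the stars stay in the region $0<a<x<b$ and that the ball $x\leq a$ contains a fixed mass $m_0\geq 0$. The Vlasov--Poisson system reads
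\begin{equation}\label{VP}
\begin{gathered}
\del_tf+p\,\del_xf+\Big(\frac{L}{x^3}-\frac{m}{x^2}\Big)\del_pf=0,\\
m(t,x)=m_0+4\pi^2\int_a^x\!\!\iint f\,dp\,dL\,dx'.
\end{gathered}
\end{equation}
By Newton's shell theorem the stars exert no force inside the ball. Hence $m_0$ may be a point mass or the mass of a steady galaxy contained in the ball. In the second case we obtain a solution of the Vlasov--Poisson system on $\IR^3\times\IR^3$ without external field.\\

Can such a galaxy pulsate forever? Kurth \cite{Ku} found an explicit family of pulsating homogeneous balls, whose distribution functions are unbounded. Numerical evidence for other pulsating solutions was given by Louis and Gerhard \cite{LG} and by Ramming and Rein \cite{RR}, and for the Einstein--Vlasov system by Andr\'easson and Rein \cite{AR}. Following Mathur \cite{Ma}, oscillations of the \emph{linearized} system were studied rigorously in \cite{HRS}, \cite{Kun}. For light shells around a point mass, \cite{HRSS} shows that the regularity of the steady state decides between linear oscillation and damping. See \cite{Re} for a survey.\\

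To our knowledge, no non-stationary time-periodic spherical solution with a bounded, compactly supported distribution function has been constructed for either nonlinear system. (In the oscillating clusters of Datta and Bondi \cite{Bo} the distribution function is a singular measure.) The difficulty is that the stars have a continuum of orbital frequencies, so that a periodic field is in resonance with a dense set of orbits.

\section{Self-gravitating particle-field systems}

We treat both theories at once. Let $\eps\geq0$ be the inverse square of the speed of light. For $\eps>0$ we write the metric as
$$-\eps^{-1}N^2dt^2+dx^2+r^2g_{S^2},\qquad N=1+\eps U,$$
where $U$ and $r$ are functions of $(t,x)$. With $\EE=\sqrt{1+\eps(p^2+L/r^2)}$ the Vlasov equation is
\begin{equation}\label{vlasov}
\del_tf+\del_pH\,\del_xf-\del_xH\,\del_pf=0,\qquad H=U\EE+\frac{p^2+L/r^2}{1+\EE}.
\end{equation}
Note that $\eps H=N\EE-1$. We couple it to the ordinary differential equations
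\begin{equation}\label{field}
\begin{aligned}
U_{xx}&=N\big(-2m/r^3+4\pi(\rho-\eps P+2\eps S)\big), & Q_x&=4\pi\eps rj,\\
r_{xx}&=\eps\big(m/r^2-4\pi r\rho\big), & m_x&=4\pi r^2(\rho r_x+\eps jQ),
\end{aligned}
\end{equation}
whose sources are the moments
$$(\rho,j,P,S)=\frac{\pi}{r^2}\iint\Big(\EE,\;p,\;\frac{p^2}{\EE},\;\frac{L}{2r^2\EE}\Big)f\,dp\,dL.$$
At $x=a$ we prescribe the Schwarzschild data
$$r=a,\quad r_x=N=\sqrt{1-2\eps m_0/a},\quad U_x=m_0/a^2,\quad Q=0,\quad m=m_0.$$
For $\eps=0$ the condition on $N$ is replaced by its limit $U=-m_0/a$. We call $g=(U_x,r_x)$ the \emph{field}. It determines $U$, $r$ and $H$.

\begin{lemma}\label{einstein}
Consider a solution of \eqref{vlasov}, \eqref{field} with smooth moments and $N,r>0$, such that $f$ vanishes near $x=a$. It solves \eqref{VP} if $\eps=0$ and the Einstein--Vlasov system if $\eps>0$.
\end{lemma}

\begin{proof}
For $\eps=0$ we get $r=x$, $m_x=4\pi x^2\rho$ and $U_x=m/x^2$. For $\eps>0$ we reduce to $\eps=1$ by replacing $(t,p,L,f,U,Q,m)$ by
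$$(\eps^{-1/2}t,\;\eps^{1/2}p,\;\eps L,\;\eps^{-1/2}f,\;\eps U,\;\eps^{1/2}Q,\;\eps m).$$
By \eqref{field}, $1-2m/r-r_x^2+Q^2$ is independent of $x$, hence zero. Let $\mathsf g$ and $\mathsf T$ be the $(t,x)$-parts of the metric and of the energy-momentum tensor. With $1-2m/r=|\nabla r|^2$, Einstein's equations are \cite[Section 3]{Ch}
$$\nabla^2r=\frac{m}{r^2}\mathsf g-4\pi r(\mathsf T-\mathsf g\tr\mathsf T),\qquad -\frac{N_{xx}}{N}=\frac{2m}{r^3}+4\pi(\tr\mathsf T-2S).$$
In components they follow from \eqref{field} once we know that
$$e_1=r_t-NQ\quad\text{and}\quad e_2=Q_t-N_xr_x+N(m/r^2+4\pi rP)$$
vanish. Testing \eqref{vlasov} with $\EE$ and with $p$ gives
\begin{align*}
(r^2\rho)_t+(Nr^2j)_x&=-N_xr^2j-2rr_tS,\\
(r^2j)_t+(Nr^2P)_x&=-N_xr^2\rho+2Nrr_xS.
\end{align*}
From these identities, \eqref{field} and $2m=r(1-r_x^2+Q^2)$ we obtain
$$\del_xe_2=-4\pi je_1,\qquad \del_x^2e_1=\frac{Qe_2-r_x\del_xe_1}{r}+\Big(4\pi(\rho+2S)-\frac{m}{r^3}\Big)e_1.$$
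Both $e_1$ and $e_2$ vanish near $x=a$, so they vanish everywhere.
\end{proof}

Let $(f_0,g_0)$ be a smooth steady state for $\eps=0$. For fixed $L>0$ consider a non-constant closed orbit $\{H=E\}$ in the strip $a<x<b$. Denote its frequency by $\Omega(E,L)$ and its turning points by $x_-<x_+$. We call the orbit \emph{regular} if
$$\del_E\Omega\neq0\qquad\text{and}\qquad \frac{\del_L\Omega}{\del_E\Omega}+\frac{1}{2x_+^2}>0.$$
In the Kepler field of a mass $m_0>0$ we have $\Omega=(-2E)^{3/2}/m_0$, so all these orbits are regular. We assume that
\begin{itemize}
\item[(S1)] $f_0=\int F(E,L)\,1_{\{H<E\}}\,dE$ for some $F\in C_c^\infty(\IR\times(0,\infty))$ with $F\geq0$,
\item[(S2)] every point in the support of $F$ belongs to a regular orbit.
\end{itemize}
Given a static field $\bar g$ near $g_0$, replace each disc $\{H<E\}$ in (S1) by the nearby disc bounded by the orbit of $\bar g$ with the same $L$ and the same frequency. Let $\Phi_0(\bar g)$ be the field generated by the resulting distribution function. Our last assumption is that
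\begin{itemize}
\item[(S3)] $1$ is not an eigenvalue of $D\Phi_0(g_0)$.
\end{itemize}
All three conditions hold for $f_0=0$.

\begin{theorem}\label{main}
Assume (S1), (S2), (S3), and let $\omega_0$ be the frequency of a regular orbit of $g_0$. For all $\eta>0$ and $k\in\IN$ there are $\omega$ with $|\omega-\omega_0|<\eta$ and $\eps_0>0$ with the following property. For every $\eps\in[0,\eps_0]$ the system \eqref{vlasov}, \eqref{field} has a $2\pi/\omega$-periodic solution $(f,g)$ such that
\begin{enumerate}
\item $f\geq0$ is Lipschitz and has compact support in $\{a<x<b,\ L>0\}$,
\item the moments and the field are smooth, and $g$ is not constant in time,
\item $\|f-f_0\|_{C^0}+\|g-g_0\|_{C^k}<\eta$.
\end{enumerate}
\end{theorem}

The strategy comes from the work of Fabert and Lamoree \cite{FL} on a particle coupled to a wave field. They fix a Diophantine ratio of periods in advance, so that the small divisors cost a fixed number of derivatives. A regularizing coupling makes up for this loss, and the resulting a priori bounds give enough compactness for a topological count of periodic solutions, see \cite[Lemmas 3.1 and 4.6]{FL}. Their coupling is regularizing because the particle is smeared out by a bump function. Our particles are points, and we put the bump function into the angular momentum instead: we average over a family of orbits which have different $L$ but the \emph{same} Diophantine frequency. The Leray--Schauder index takes the place of the cuplength.\\

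We create a neutral mode by modifying the steady state near a resonance, as Lin and Zeng \cite{LZ} did for plasmas. Their waves are steady in a moving frame and involve no small divisors.

\begin{remark}
Theorem \ref{main} has the following limits.
\begin{enumerate}
\item We do not claim that the period is minimal, that $f$ is $C^1$, or that $f(t)$ is a rearrangement of $f_0$.
\item The theorem does not require $f_0$ to be small, but we verify (S2) and (S3) only for light shells. Polytropes and King models enter the corollaries below as steady cores inside a pulsating halo.
\end{enumerate}
\end{remark}

\begin{corollary}\label{newton}
Consider the Vlasov--Poisson system.
\begin{enumerate}
\item Let $f_c\neq0$ be any spherically symmetric steady state with compact support. Then there are non-stationary time-periodic solutions $f_c+f$, where $f\geq0$ is Lipschitz, compactly supported and arbitrarily small in $L^1\cap L^\infty$.
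\item Let $m_0>0$, and let $F$ be as in (S1) and supported on non-circular Kepler orbits in $a<x<b$. For every sufficiently small $\lambda>0$, the steady shell with profile $\lambda F$ is a uniform limit of non-stationary time-periodic solutions of \eqref{VP}.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) take $f_0=0$, let $m_0$ be the mass of $f_c$, and let $a$ exceed its radius. In (2) the potential of the shell solves an initial value problem in $x$ which depends smoothly on $\lambda$. So $g_0$ tends to the Kepler field in $C^\infty$ as $\lambda\to0$, which gives (S2). The estimate in the proof of Lemma \ref{smoothing} is linear in the profile and gives $D\Phi_0(g_0)=O(\lambda)$, hence (S3).
\end{proof}

\begin{corollary}\label{relativity}
Take a Schwarzschild black hole, or a static, spherically symmetric, asymptotically flat solution of the Einstein--Vlasov system with a regular centre, compactly supported matter and positive mass. For every $R$ there is a spherically symmetric, asymptotically flat solution with smooth metric which agrees with it for $r\leq R$, is time-periodic outside the black hole (if there is one), and has no Killing fields other than the rotations. The added matter has a Lipschitz distribution function of compact support and arbitrarily small mass.
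\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $f_0=0$, $m_0=1$ and small $\eta,\eps>0$, and pass to units with $\eps=1$. The ratio of the inner mass to the inner radius becomes $\eps/a$. After a homothety the inner mass is the given one, and the inner radius is as large as we like. So we can attach the given solution on the inside. By Birkhoff's theorem, a strip near $x=b$ is isometric to a neighbourhood of a timelike cylinder in a Schwarzschild exterior. The shift by one period acts there as a time translation, and it extends when we attach this exterior.

Near $x=a$ every Killing field is the sum of a rotation and a multiple $c\,\del_t$. Subtract the rotation. The lines $t=\mathrm{const}$ are geodesics, and both the Killing field and $c\,\del_t$ are Jacobi fields along them. Hence the two agree for $a\leq x\leq b$. Since $g$ depends on $t$, we get $c=0$.
\end{proof}

This contrasts with the rigidity of time-periodic black holes proved by Dafermos \cite{Da} for other matter models. It is consistent with the theorem of Alexakis and Schlue \cite{AS} that periodic vacuum spacetimes are stationary near infinity.\\

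To see why the method works, consider the two halves of \eqref{VP} separately.
\begin{enumerate}
\item Suppose that the field is given, periodic and close to a static one. For each $L$, KAM theory provides an invariant curve with a prescribed Diophantine frequency. Any superposition of the indicator functions of the enclosed discs solves the Vlasov equation. Such an $f$ is constant across the resonance zones, so the motion inside these zones plays no role. The variation of the curve is $9/8$ derivatives less regular than the variation of the force.
\item Suppose that $f$ is given and solves the Vlasov equation. Its moments gain $1/4$ derivative by velocity averaging. Since $m_x$ and $m_t$ are both moments, the force gains one more derivative in $(t,x)$.
\end{enumerate}

\section{Properties of the self-consistency map}\label{properties}

Fix $\omega>0$ and $\gamma>0$. Put $\IT=\IR/(2\pi\omega^{-1}\IZ)$ and
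$$\DD_\gamma=\big\{\alpha:\ |k\alpha/\omega-\ell|\geq\gamma k^{-9/8}\ \text{ for all }k\geq1,\ \ell\in\IZ\big\}.$$
Let $\IH_s=H^s(\IT\times[a,b],\IR^2)$ and $\IH_\infty=\bigcap_s\IH_s$. All Sobolev norms are written $\|\cdot\|_s$. Every statement of this section also has a \emph{static version}, with the same proof. There all functions are independent of $t$, no small divisors occur, and the condition $\alpha\in\DD_\gamma$ is dropped.\\

A \emph{chart} is a smooth family of regular orbits $\{H=e(\alpha,L)\}$ of $g_0$ with frequency $\alpha$, where $(\alpha,L)$ ranges over a product $A\times J$ of compact intervals. Every regular orbit lies in the interior of a chart. Regularity says that $\del_L(H-e)>0$ on the orbit, so for fixed $\alpha$ the orbits move strictly inwards as $L$ grows. Let $(\vt,I)$ be action-angle coordinates, with $\vt=0$ at $x_-$, and let $w=\del_pH$ be the velocity. Then
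\begin{equation}\label{embedding}
\del_I^2H\neq0,\qquad\text{and}\qquad(\vt,L)\mapsto(x,w)\ \text{ is an embedding for each }\alpha.
\end{equation}
We fix finitely many charts. They persist, together with \eqref{embedding}, for all $(\eps,\bar g)$ in a neighbourhood $\UU$ of $(0,g_0)$, where $\bar g$ denotes a smooth static field.\\

We use smooth tame maps in the sense of Hamilton \cite{Ha}. Products, compositions, inverses of diffeomorphisms and solution operators of ordinary differential equations are smooth tame. The Nash--Moser theorem \cite[III.1.1.1]{Ha} states that a smooth tame map between tame Fr\'echet spaces has a local smooth tame inverse, provided that its derivative is invertible on an open set and the family of inverses is smooth tame.

We say that a linear map $\dot h\mapsto y$ depending on a small $h\in\IH_\infty$ has \emph{order} $d$ if there are $s_0,\sigma$ such that for all large $s$
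$$\|y\|_s\leq C_s\big(\|\dot h\|_{s+d}+\|h\|_{s+\sigma}\|\dot h\|_{s_0}\big).$$
By the usual product and composition estimates, the order is preserved when we multiply $y$ by a function, or compose it with a diffeomorphism, that depends tamely on $h$.\\

The first lemma is Moser's invariant curve theorem with $L$ as a parameter. We give a proof in the manner of Herman, see \cite{Bost}, because we need the order of the derivative. Put $\Sigma=\IT\times(\IR/2\pi\IZ)\times J$. Integrals over the tori $L=\mathrm{const}$ in $\Sigma$ are denoted by $\langle\cdot\rangle$.

\begin{lemma}\label{tori}
Let $(\eps,\bar g,\alpha)$ range over a compact subset of $\UU\times(A\cap\DD_\gamma)$, and use the action-angle coordinates of $(\eps,\bar g)$. For $h$ near $0$ in $\IH_\infty$ there is a locally unique $u\in C^\infty(\Sigma)$ such that the graph $I=u(t,\vt,L)$ is invariant for the field $\bar g+h$ and carries a flow conjugate to $\del_t+\alpha\del_\theta$ by a diffeomorphism close to the identity. The map $h\mapsto u$ is smooth tame, uniformly and continuously in $(\eps,\bar g,\alpha)$. Its derivative has order $9/8$.
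\end{lemma}

\begin{proof}
We work in the tame spaces of continuous maps from the compact parameter set to $C^\infty$, which takes care of uniformity and continuity. For small $\psi\in C^\infty(\Sigma)$ with $\langle\psi\rangle=0$ put
$$\theta=\vt+\psi,\qquad q=1+\psi_\vt,\qquad \beta=(\alpha-\psi_t)/q,\qquad X=\del_t+\beta\del_\vt.$$
In the coordinates $(t,\theta,L)$ we have $X=\del_t+\alpha\del_\theta$. Hence $Xy=G$ is solvable if and only if $\langle qG\rangle=0$. The solution is unique up to a function of $L$ and loses $9/8$ derivatives. Moreover $q_t+(\beta q)_\vt=0$, so that
$$v_t+(\beta v)_\vt=qX(v/q).$$

The map $(\psi,c)\mapsto c+\beta$, where $c\in C^\infty(J)$, has derivative $\dot c-q^{-1}X\dot\psi$. This equals a given $\dot B$ for exactly one $(\dot\psi,\dot c)$, and then
\begin{equation}\label{cdot}
\dot c=\langle q^2\dot B\rangle/\langle q^2\rangle.
\end{equation}
By the Nash--Moser theorem, every $B\in C^\infty(\Sigma)$ near $\alpha$ has the form $c+\beta$, with $(\psi,c)$ smooth tame in $B$. We apply this to $B=\del_IH(t,\vt,u,L)$ and put
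$$\mathcal G(h,u)=\big(u_t+\del_\vt[H(t,\vt,u,L)-cu],\ c\big).$$
The first component has mean zero on each torus. The zeros of $\mathcal G$ are the required graphs, and the chart provides a zero for $h=0$. We have
$$D_u\mathcal G\cdot v=\big(qX(v/q)-\dot c\,u_\vt,\ \dot c\big),\qquad \dot c=\langle q^2\,\del_I^2H\,v\rangle/\langle q^2\rangle.$$
The two components determine $v$ up to adding $c'(L)q$. The formula for $\dot c$ then determines $c'$, because $\langle q^3\del_I^2H\rangle\neq0$. So the Nash--Moser theorem applies to $(h,u)\mapsto(h,\mathcal G(h,u))$.

The derivative $v=Du(h)\dot h$ solves
\begin{equation}\label{linearized}
v_t+(\beta v)_\vt=G:=-\del_\vt[\dot H(t,\vt,u,L)],\qquad \big\langle q^2(\del_I^2H\,v+\del_I\dot H)\big\rangle=0.
\end{equation}
Here $\dot H$ is linear in $(\dot U,\dot r)=\int_a^x\dot h\,dx'$. Thus $G$ and $\del_I\dot H$ involve only $\dot h$ and its primitive, pulled back by $(t,\vt,L)\mapsto(t,x)$. By \eqref{embedding} this map is an embedding followed by a projection. Hence $G$ and $\del_I\dot H$ have order $0$, and $v$ has order $9/8$.
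\end{proof}

Let $D_{i,\alpha,L}(t)$ be the disc in the $(x,p)$-plane bounded by this graph in the $i$-th chart. Fix smooth weights $\mu_i(\alpha,L)\geq0$ which vanish for $L$ near $\del J_i$. For finite positive measures $\nu_i$ on $A_i\cap\DD_\gamma$ put
\begin{equation}\label{layers}
f=\sum_i\int\mu_i(\alpha,L)\,1_{D_{i,\alpha,L}(t)}(x,p)\,d\nu_i(\alpha).
\end{equation}
This solves \eqref{vlasov} for the field $\bar g+h$. Let $\Phi$ be the field obtained by solving \eqref{field} with this $f$. We define the \emph{self-consistency map} by
$$\Psi_\kappa(h)=\Phi-\bar g,\qquad\kappa=(\eps,\bar g,\nu).$$
Its fixed points are periodic solutions of \eqref{vlasov}, \eqref{field}. Measures carry the weak topology, and $\kappa$ ranges over a compact set. We only consider $\kappa$ for which, when $h=0$, the solution of \eqref{field} exists on $[a,b]$ with $N,r>0$. This condition is open and always holds for $\eps=0$.

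By uniqueness in Lemma \ref{tori}, $\Psi_\kappa$ commutes with time translations and with $t\mapsto-t$. On static $h$ it agrees with its static version.

\begin{lemma}\label{smoothing}
$\Psi_\kappa$ is smooth tame, uniformly and continuously in $\kappa$. Its derivative has order $-1/8$.
\end{lemma}

\begin{proof}
Each moment is an integral with respect to $\nu$ of terms $\iint\phi\,\mu\,1_D\,dp\,dL$, where we regard the argument $r$ of $\phi$ as an independent variable. Put $\hat\phi=\int_0^p\phi\,dp'$. By Stokes' theorem this term is the density of the push-forward of $\mu\,\hat\phi\,x_\vt\,d\vt\,dL$ to the $x$-axis. We compute it by passing to the coordinates $(x,w)$ of \eqref{embedding} and integrating over $w$. So it is a smooth function which depends tamely on $h$. The first claim follows.

Write $Z=(U,r,U_x,r_x,Q,m)$. Linearizing \eqref{field} and using variation of constants gives
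$$\dot Z(t,x)=W(t,x)\int_a^x\!\!\iint\phi\,\dot f\,dp\,dL\,dx',$$
with a matrix $W$ and a new vector $\phi(t,x,p,L)$, both smooth and tame in $h$. It suffices to estimate the contribution of one $\alpha$, for which $\dot f=\mu v\,\delta(I-u)$. Define $n$ and $n_G$ by
$$n\,dx\,dw=\mu v\,d\vt\,dL,\qquad n_G\,dx\,dw=\mu G\,d\vt\,dL.$$
They have compact support and orders $9/8$ and $0$. We restrict $\phi$ to the graphs and view it as a function of $(t,x,w)$. Since $Xx=w$, equation \eqref{linearized} becomes
\begin{equation}\label{kinetic}
(\del_t+w\del_x)(\phi n)=-\del_w\big((Xw)\phi n\big)+\phi n_G+(X\phi)n.
\end{equation}
The averaging lemma of DiPerna and Lions \cite{DL} states that, for functions supported in a fixed compact set, $(\del_t+w\del_x)y=y_0+\del_wy_1$ implies
$$\Big\|\int y\,dw\Big\|_{1/4}\leq C\big(\|y\|_0+\|y_0\|_0+\|y_1\|_0\big).$$
Only the support in $w$ matters, and Fourier multipliers in $(t,x)$ commute with the equation. So all indices may be raised by $s\geq0$. Hence $\int\phi n\,dw$ has order $7/8$ for every such $\phi$.

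Now let $\mathcal I=\int_a^x\int\phi n\,dw\,dx'$. By \eqref{kinetic},
$$\mathcal I_x=\int\phi n\,dw,\qquad \mathcal I_t=-\int w\phi n\,dw+\int_a^x\!\!\int\big(\phi n_G+(X\phi)n\big)\,dw\,dx'.$$
Thus $\mathcal I$, $\mathcal I_x$ and $\mathcal I_t$ have order $7/8$, so $\mathcal I$ has order $-1/8$.
\end{proof}

By Lemma \ref{smoothing} there are $s_0$, $\sigma$ and $s_1\geq s_0+\sigma+1$ such that, for $\|h\|_{s_1}$ small and $s\geq s_0$,
\begin{gather}
\|D\Psi_\kappa(h)\dot h\|_{s+1/8}\leq C_s\big(\|\dot h\|_s+\|h\|_{s+\sigma}\|\dot h\|_{s_0}\big),\label{R1}\\
\|D^2\Psi_\kappa(h)[\dot h,\dot h]\|_0\leq C\|\dot h\|_{s_1}^2.\label{R2}
\end{gather}
A telescoping argument, as in \cite{Ho}, turns this into an a priori bound for the nonlinear map.

\begin{lemma}\label{apriori}
For $h$ in a small ball of $\IH_{s_1}$ and all $s\geq s_1$ we have
$$\|\Psi_\kappa(h)-\Psi_\kappa(0)\|_{s+1/16}\leq C_s\|h\|_s.$$
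The map $(\kappa,h)\mapsto\Psi_\kappa(h)\in\IH_{s_1}$ extends continuously to this ball and is compact. It is differentiable at $h=0$, uniformly in $\kappa$. The fixed points form a bounded subset of $\IH_\infty$.
\end{lemma}

\begin{proof}
Let $h$ be smooth. Put $h_0=0$, and for $k\geq1$ let $h_k$ be a smoothing of $h$ at frequency $2^k$. Then $\|h_k\|_{s'}\leq C2^{k(s'-s)}\|h\|_s$ for $s'\geq s$, and $\|h-h_k\|_{s'}$ obeys the same bound for $s'\leq s$. We apply \eqref{R1} with index $s-1/16$ along the segment from $h_k$ to $h_{k+1}$ and get
$$\|\Psi_\kappa(h_{k+1})-\Psi_\kappa(h_k)\|_{s+1/16}\leq C_s\big(2^{-k/16}+2^{k(\sigma+s_0-s_1)}\|h\|_{s_1}\big)\|h\|_s.$$
Summing over $k$ proves the bound.

By \eqref{R1} with $s=s_0$, the map $\Psi_\kappa$ is Lipschitz on the ball for the norm $\|\cdot\|_{s_0}$. Its image is bounded in $\IH_{s_1+1/16}$. Interpolation gives the continuous extension, and Rellich's theorem gives compactness. The bound passes to the extension, and iterating it controls all norms of a fixed point.

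Finally, $\Psi_\kappa(h)-\Psi_\kappa(0)-D\Psi_\kappa(0)h$ is $O(\|h\|_{s_1}^2)$ in $\IH_0$ by \eqref{R2}, and $O(\|h\|_{s_1})$ in $\IH_{s_1+1/16}$. So it is $o(\|h\|_{s_1})$ in $\IH_{s_1}$.
\end{proof}

\begin{lemma}\label{lipschitz}
If the measures $\nu_i$ have bounded densities, then the function \eqref{layers} is Lipschitz.
\end{lemma}

\begin{proof}
Let $u,u'$ be the graphs for two nearby frequencies $\alpha,\alpha'$ in one chart. Fix $L$ and put $d=u'-u$. Subtracting the two invariance equations gives $qX(d/q)=\del_\vt(\zeta d^2)$ with $\zeta$ bounded in $C^\infty$. Hence, for some constant $c$,
$$\|d-cq\|_{C^0}\leq C\|d^2\|_{C^4}\leq C\|d\|_{C^4}\|d\|_{C^0}.$$
By continuity in $\alpha$ the factor $\|d\|_{C^4}$ is small, and $q$ is close to $1$. So $\max|d|\leq2\min|d|$. The function $X'\theta=\alpha+(\beta'-\beta)q$ has average $\alpha'$ along the orbits of $X'$. Therefore
$$|\alpha-\alpha'|\leq C\max|d|\leq2C\min|d|.$$
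The graphs are uniformly Lipschitz. It follows that the set of $\alpha$ whose graph separates two given nearby points has measure at most a constant times their distance.
\end{proof}

\section{Bifurcation in infinite dimensions}

We call a fixed point $h$ \emph{nondegenerate} on a closed invariant subspace of $\IH_{s_1}$ if $1$ is not an eigenvalue of $D\Psi_\kappa(h)$ there. Its \emph{index} is then $(-1)^n$, where $n$ is the number of real eigenvalues larger than $1$, counted with algebraic multiplicity. By \eqref{R1} the generalized eigenvectors in question are smooth, so these notions do not depend on $s_1$. Part (3) below is Krasnosel'skii's argument. For the Leray--Schauder degree we refer to \cite{De}.

\begin{proposition}\label{degree}
The following holds, also in the static version.
\begin{enumerate}
\item $D\Psi_\kappa(h)$ is a compact operator on $\IH_{s_1}$. It is norm continuous in $\kappa$ and $h\in\IH_\infty$.
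\item Let $0$ be a nondegenerate fixed point of $\Psi_{\kappa_0}$. Then $\Psi_\kappa$ has a unique small fixed point for $\kappa$ near $\kappa_0$. It is nondegenerate and depends continuously on $\kappa$ in $\IH_\infty$.
\item Let $\Psi_\kappa(0)=0$ along a path of parameters. Suppose that on some closed invariant subspace $0$ is nondegenerate at both ends, with different indices. Then every sufficiently small sphere in this subspace contains a fixed point for some parameter on the path.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{R1} the operators are locally uniformly bounded from $\IH_{s_1-1/8}$ to $\IH_{s_1}$. They are strongly continuous on smooth vectors. The unit ball of $\IH_{s_1}$ is precompact in $\IH_{s_1-1/8}$, which proves (1).

By Lemma \ref{apriori} the degree of $1-\Psi_\kappa$ on a small ball around a nondegenerate fixed point $0$ is defined and equals the index. Homotopy invariance gives (3) and the existence in (2). The fixed points in (2) are bounded in $\IH_\infty$, so they tend to $0$ in $\IH_\infty$ as $\kappa\to\kappa_0$. Now (1) gives nondegeneracy. Applied to the mean of $D\Psi_\kappa$ over the segment between two fixed points, it also gives uniqueness. Continuity follows from uniqueness and compactness.
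\end{proof}

We compute the index for $\eps=0$, a static field $\bar g$ with $r=x$, and finitely supported $\nu$. Let $\YY=L^2([a,b],x^{-2}dx)$, with inner product $(\cdot,\cdot)$. On the outgoing half of the orbit $(\alpha,L)$ the angle is a function $\vt(x)\in[0,\pi]$. Put $\xi_k(x)=\sin k\vt(x)$ on $[x_-,x_+]$ and $\xi_k=0$ elsewhere. The operator
$$K(z)=16\pi\sum_i\iint\mu_i(\alpha,L)\sum_{k\geq1}\frac{\alpha}{k^2\alpha^2-z^2}\;\xi_k\otimes\xi_k\;dL\,d\nu_i(\alpha)$$
is Mathur's operator, see \cite{Ma}, \cite{HRS}. It is meromorphic in $z$ with values in the trace class on $\YY$, symmetric for real $z$, and tends to $0$ as $z\to i\infty$.

\begin{lemma}\label{mathur}
Let $\ell\geq1$. On the harmonic $\cos\ell\omega t$, the operator $D\Psi_\kappa(0)$ has the same nonzero eigenvalues as $K(\ell\omega)$, with the same algebraic multiplicities. Moreover $\|K(\ell\omega)\|\leq C\ell^{-1/8}$, uniformly for $\kappa$ in a compact set as in Section \ref{properties}.
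\end{lemma}

\begin{proof}
For $\eps=0$ the second component of $D\Psi_\kappa(0)$ vanishes. So it suffices to consider $\dot h=(x^{-2}y(x)e^{izt},0)$ with $z=\pm\ell\omega$. Its image is $(x^{-2}\dot m(x)e^{izt},0)$.

We have $\dot H=Y(x)e^{izt}$ with $Y'=x^{-2}y$. Along an orbit write $Y=\sum_kY_ke^{ik\vt}$. Then $Y_{-k}=Y_k$, and integration by parts gives $kY_k=-(y,\xi_k)/\pi$. By \eqref{linearized} the Fourier coefficients of $v$ are
$$v_k=-\frac{kY_k}{z+k\alpha}.$$
In particular $v_0=0$, so $\dot m(b)=0$. For a test function $\tilde y$ it follows that
\begin{align*}
(\dot m,\tilde y)&=-\int\dot m_x\tilde Y\,dx=-8\pi^3\sum_i\iint\mu_i\sum_{k\in\IZ}v_k\tilde Y_k\,dL\,d\nu_i\\
&=16\pi^3\sum_i\iint\mu_i\sum_{k\geq1}\frac{\alpha k^2Y_k\tilde Y_k}{k^2\alpha^2-z^2}\,dL\,d\nu_i=(K(z)y,\tilde y).
\end{align*}

By \eqref{R1}, $K(\ell\omega)$ is therefore compact on the dense subspace $H^{s_1}([a,b])$ of $\YY$. For the norm induced by $\|\dot h\|_{s_1}$ its operator norm there is at most $C\ell^{-1/8}$. By a theorem of Lax \cite{La}, a symmetric operator which is compact on a dense, continuously embedded Banach subspace has the same nonzero spectrum and the same generalized eigenspaces on both spaces. This proves both claims.
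\end{proof}

We now turn to the steady state of Theorem \ref{main}. Cover the support of $F$ by the interiors of charts $i\geq1$, take a subordinate partition of unity $\zeta_i$, and put
$$\mu_i(\alpha,L)=(\zeta_iF)(e_i(\alpha,L),L)\,|\del_\alpha e_i|.$$
Then $f_0$ is given by \eqref{layers} with $\nu_i$ the Lebesgue measure. By (S3) and the static version of Proposition \ref{degree}(2), all measures close to these determine nondegenerate steady states. We choose finitely supported measures $\nu_i^*$, with atoms in the interior of $A_i$, and denote the field of the corresponding steady state by $g_*$. It is as close to $g_0$ as we like.

Let chart $0$ contain the given orbit of frequency $\omega_0$ in its interior. Its weight $\mu_0=\chi(L)$ is chosen below. A second application of Proposition \ref{degree}(2) then gives nondegenerate static solutions $\bar g(\eps,\nu)$ for $(\eps,\nu)$ in a compact neighbourhood of $\eps=0$, $\nu_0=0$, $\nu_i=\nu_i^*$. From now on we take $\bar g=\bar g(\eps,\nu)$, so that $\Psi_\kappa(0)=0$.

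We call $\alpha$ \emph{admissible} if $|k\alpha/\omega-\ell|\geq ck^{-17/16}$ for some $c>0$ and all $k\geq1$, $\ell\in\IZ$. Let $\IH^{(\ell)}\subset\IH_{s_1}$ consist of the functions which are even in $t$ and have period $2\pi/(\ell\omega)$.

\begin{proposition}\label{jump}
There are $\omega$ arbitrarily close to $\omega_0$, a weight $\chi\geq0$, an integer $\ell_*\geq1$ and arbitrarily small $\delta>0$ with the following property. Consider the path with $\eps=0$ and $\nu_i=\nu_i^*$ for $i\geq1$, on which $\nu_0$ is an atom of mass $\lambda\delta$ at $\omega(1+\delta)$, for $0\leq\lambda\leq1$. Then all atoms are admissible, and the fixed point $0$ is nondegenerate on $\IH^{(\ell_*)}$ for $\lambda=0$ and $\lambda=1$, with different indices.
\end{proposition}

\begin{proof}
\emph{Choice of $\omega$.} Let $K$ be Mathur's operator for $\nu^*$ and $g_*$. The function $\det(1-K(z))$ is holomorphic outside a discrete set and tends to $1$ as $z\to i\infty$. So it has only countably many zeros. For almost every $\omega$ all atoms of $\nu^*$ are admissible and $1-K(\ell\omega)$ is invertible for every $\ell\geq1$. Fix such an $\omega$ near $\omega_0$, in the interior of $A_0$.\\

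\emph{Choice of $\chi$.} Let $\xi_k^L$ belong to the orbit $(\omega,L)$ of $g_*$ in chart $0$, and put
$$B_\ell=\frac{8\pi}{\omega\ell^2}\int\chi(L)\,\xi_\ell^L\otimes\xi_\ell^L\,dL.$$
The functions $\xi_1^L$ have strictly nested supports, so they span a space of infinite dimension. The symmetric operator $(1-K(\omega))^{-1}$ is a compact perturbation of the identity. Hence it is not negative semidefinite on this space. So for suitable $L_1,\ldots,L_n$ in the interior of $J_0$, the symmetric matrix
$$\Gamma_{ik}=-\big(\xi_1^{L_i},(1-K(\omega))^{-1}\xi_1^{L_k}\big)$$
has a negative principal minor. After discarding some points we have $\det\Gamma<0$. For large $c>0$ the last factor in
$$\det\Big(1-K(\omega)-c\sum_i\xi_1^{L_i}\otimes\xi_1^{L_i}\Big)=\det(1-K(\omega))\,\det(1+c\Gamma)$$
is negative. Taking for $\chi$ a sum of narrow bumps at the $L_i$, we achieve that $\det(1-K(\omega)-B_1)$ and $\det(1-K(\omega))$ have opposite signs.

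The entire functions $c\mapsto\det(1-K(\ell\omega)-cB_\ell)$ do not vanish at $0$. After multiplying $\chi$ by a constant close to $1$, we may therefore assume that $1-K(\ell\omega)-B_\ell$ is invertible for all $\ell$. The set of $\ell$ for which subtracting $B_\ell$ changes the sign of the determinant contains $1$. It is finite because $K(\ell\omega)$ and $B_\ell$ tend to $0$. Let $\ell_*$ be its largest element.\\

\emph{Choice of $\delta$.} Let $\delta=1/(M+\sqrt2)$ with a large integer $M$. Then $1+\delta$ is a quadratic irrational, so $\omega(1+\delta)$ is admissible. We claim that
\begin{equation}\label{uniform}
|k(1+\delta)-\ell|\geq\frac{1}{8k}\qquad\text{for }k\geq1,\ \ell\neq k.
\end{equation}
Put $d=\ell-k$. The left side equals $\delta|k-dM-d\sqrt2|$, which is at least $\delta/(4|d|)$. If it is at most $1/2$, then $k\delta\geq|d|/2$, and \eqref{uniform} follows.

Let $K^\delta$ be Mathur's operator at $\lambda=1$. The static field there tends to $g_*$ as $\delta\to0$. We split $K^\delta(\ell\omega)$ into three parts.
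\begin{itemize}
\item The charts $i\geq1$ contribute an operator which tends to $K(\ell\omega)$ for each $\ell$. By Lemma \ref{mathur}, applied to these charts alone, its norm is at most $C\ell^{-1/8}$, uniformly in $\delta$.
\item In chart $0$, the term $k=\ell$ has the coefficient $16\pi(1+\delta)/(\omega\ell^2(2+\delta))$. It tends to $B_\ell$ and has norm at most $C\ell^{-2}$.
\item The terms $k\neq\ell$ in chart $0$ have total norm at most
$$C\delta\sum_{k\neq\ell}\frac{1}{(k+\ell)\,|k(1+\delta)-\ell|}\leq C'\delta,$$
uniformly in $\ell$. Here we use \eqref{uniform} for the at most two terms with $|k(1+\delta)-\ell|<1$, and the Cauchy--Schwarz inequality for the others.
\end{itemize}
Hence, for small $\delta$ and all $\ell\geq1$, the number $\det(1-K^\delta(\ell\omega))$ is nonzero and has the sign of $\det(1-K(\ell\omega)-B_\ell)$.

The index on $\IH^{(\ell_*)}$ is the product of the indices on the harmonics $0,\ell_*,2\ell_*,\ldots$. The static factor is constant along the path, because the static solutions are nondegenerate. By Lemma \ref{mathur} the other factors are the signs of the determinants, and only the one for $\ell_*$ changes.
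\end{proof}

To obtain a Lipschitz distribution function we spread out the atoms.

\begin{lemma}\label{density}
An admissible $\alpha$ is a Lebesgue density point of $\DD_\gamma$ for all small $\gamma$.
\end{lemma}

\begin{proof}
We may assume $\omega=1$ and $\gamma\leq c/2$. The complement of $\DD_\gamma$ is the union of the intervals of radius $\gamma k^{-17/8}$ around the reduced fractions $\ell/k$. If such an interval meets $[\alpha-\tau,\alpha+\tau]$, then $|\alpha-\ell/k|\leq2\tau$, and hence $k\geq k_0:=(c/2\tau)^{16/33}$. At most $1+16n^2\tau$ of these fractions have $n\leq k<2n$. Summing over $n=k_0,2k_0,4k_0,\ldots$ bounds the total length by $C(k_0^{-17/8}+\tau k_0^{-1/8})=o(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the path of Proposition \ref{jump}, and choose $\gamma$ so small that Lemma \ref{density} applies to all atoms. Replace each atom at $\alpha$ by the multiple of the Lebesgue measure on $\DD_\gamma\cap[\alpha-\tau,\alpha+\tau]$ that has the same mass, and replace $\eps=0$ by any $\eps\in[0,\eps_0]$. If $\tau$ and $\eps_0$ are small, then by Proposition \ref{degree}(1) the ends of the new path are still nondegenerate on $\IH^{(\ell_*)}$, with different indices.

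Proposition \ref{degree}(3) gives arbitrarily small fixed points $h\neq0$. By Lemma \ref{apriori} they are smooth and small in $\IH_\infty$. Along the whole path $0$ is nondegenerate among static functions, so by uniform differentiability it is uniformly isolated among static fixed points. Hence $h$ depends on $t$.

The field $g=\bar g+h$ and the function $f$ of \eqref{layers} solve \eqref{vlasov}, \eqref{field}. The moments are smooth by the proof of Lemma \ref{smoothing}. The function $f$ is nonnegative and has compact support, and it is Lipschitz by Lemma \ref{lipschitz}.

It remains to check the distance to $(f_0,g_0)$. By choosing first $\nu^*$, then $\delta$, then $\tau$ and $\eps_0$, and finally $h$, we make $g$ as close to $g_0$ in $C^k$ as we like. The curves $\del D_{i,\alpha,L}(t)$ are then uniformly close to the orbits of $g_0$, which in each chart are strictly nested in $\alpha$. So for every point, the set of $\alpha$ in the support of $\nu_i$ whose disc contains it is squeezed between two almost equal intervals, the same as for $f_0$. The measures $\nu_i$ with $i\geq1$ are weakly close to the Lebesgue measure, hence uniformly close to it on intervals, and $\nu_0$ has mass at most $\delta$. Therefore $f$ is uniformly close to $f_0$.
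\end{proof}

\end{document}
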